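\documentclass[tbtags,reqno]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\fS}{\mathfrak S}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Pieri formulas and lattice diagrams]
{Pieri formulas for the Garsia--Haiman modules and the lattice diagram conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lattice diagram conjecture of F.~Bergeron, N.~Bergeron, Garsia,
Haiman and Tesler is proved. It extends the $n!$ theorem to the diagram
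of a partition from which an arbitrary square has been removed. The proof
rests on a decomposition of the Garsia--Haiman module over the polynomial
ring in its last two variables. A Pieri formula for the Macdonald
polynomials with neither signs nor denominators follows.
\end{abstract}
\maketitle

\section{Introduction}

Lapointe and Vinet \cite{LV} built creation operators out of the Pieri
formulas, with the aim of understanding why the coefficients of the
Macdonald polynomials are polynomials in $q,t$. Integrality, and
positivity as well, are now explained by Haiman's $n!$ theorem \cite{H},
conjectured in \cite{GH}: the modified Macdonald polynomial
$\tilde H_\mu$ is the character of the space $M_\mu$ spanned by the
derivatives of a determinant attached to the diagram of $\mu$. This
statement does not say what the Pieri formula, whose coefficients are
rational functions, means for the modules themselves. An answer was
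proposed in 1999 by F.~Bergeron, N.~Bergeron, Garsia, Haiman and Tesler
\cite{BBGHT}. They removed an arbitrary square $s$ from the diagram and
conjectured that the resulting space $M_{\mu/s}$ is a specified multiple
of the regular representation, with a character given by an extension of
the Pieri formula. When $s$ is a corner this is the $n!$ theorem, and when
$s$ is the origin it is the usual Pieri formula. We prove the conjecture
for all $\mu$ and $s$.

The upper bound for $\dim M_{\mu/s}$ was obtained in \cite{BBGHT}, and the
part of $M_{\mu/s}$ involving one set of variables was treated in
\cite{ABB}. The conjecture grew out of the ``science fiction'' of Bergeron
and Garsia \cite{BG}, which concerns the intersections of the modules
obtained by removing corners of $\mu$. These intersections have been much
studied lately. After the work of Kim, Lee and Oh \cite{KLO}, Butler's
conjecture on their characters was proved by Guo, Kang and Xiong
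\cite{GKX} and by Khoroshkin and Makedonskyi \cite{KM}, and the $N!/k$
conjecture on their dimensions is the subject of \cite{KM,GKSX}. Our
argument also describes these intersections (Lemma~\ref{split} and
Theorem~\ref{pieces}(i)); no priority is claimed for those two statements.

The main step is Theorem~\ref{dec}. It says that, as a module over the
last two variables, the Garsia--Haiman ring is a direct sum of cokernels
of exterior powers of one explicit bidiagonal matrix. Section~3 derives
the conjecture from it. Sections~4 and~5 prove it, using the geometry of
\cite{H} and the refined form of the polygraph theorem given there. Bases
and the positive form of the Pieri formula are presented at the end.

\section{Definitions \cite{M,H,BBGHT}}

We identify a partition $\mu$ of $n$ with its diagram, the set of squares
$(i,j)\in\mathbb N^2$ such that $j<\mu_{i+1}$. The row index $i$ and the
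column index $j$ thus start at $0$. The arm and the leg of a square $s$
are denoted $a_\mu(s)$ and $\ell_\mu(s)$, and $\mu/s$ is the diagram with
$s$ removed. The corners of $\mu$ are the squares for which $\mu/s$ is a
partition. We list them as
\begin{equation}
s_r=(i_r,j_r),\qquad i_1>\dots>i_m,\qquad j_1<\dots<j_m .
\end{equation}
The \emph{shadow} of $s=(i,j)$ is
\begin{equation}
\tau(s)=\{(i',j')\in\mu:\ i'\ge i,\ j'\ge j\}.
\end{equation}
It is a translate of a partition, with which we identify it. Its corners
are the $s_r$ that it contains.

Let $A_n=\C[x_1,y_1,\dots,x_n,y_n]$, with the diagonal action of the
symmetric group $\fS_n$. To a set $D$ of $n$ squares one associates
\begin{equation}
\Delta_D=\det\bigl(x_k^{\,i}y_k^{\,j}\bigr)_{1\le k\le n,\ (i,j)\in D}.
\end{equation}
Let $M_D$ be the span of $\Delta_D$ and all its partial derivatives, and
let $R_D$ be the quotient of $A_n$ by the ideal of the $f$ such that
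$f(\partial)\Delta_D=0$. The pairing $(f(\partial)h)(0)$ makes $M_D$ and
$R_D$ dual in each bidegree, so they are isomorphic bigraded
$\fS_n$-modules. We write $\ch$ for the Frobenius characteristic of a
bigraded module, or the Hilbert series of a bigraded vector space, with
$t$ recording the degree in $x$ and $q$ the degree in $y$.

The modified Macdonald polynomials are obtained from the integral forms
$J_\mu$ by the plethystic substitution
\begin{equation}
\tilde H_\mu=t^{\sum_i(i-1)\mu_i}\,J_\mu\bigl[X/(1-t^{-1});q,t^{-1}\bigr].
\end{equation}
They are linearly independent over $\mathbb Q(q,t)$. The $n!$ theorem
\cite{H} states that $R_\mu$ is the regular representation of $\fS_n$ and
that
\begin{equation}\label{nfact}
\ch R_\mu=\tilde H_\mu .
\end{equation}
Restriction to $\fS_{n-1}$ corresponds to $\partial/\partial p_1$, and the
Pieri formula reads
\begin{equation}\label{pieri}
\frac{\partial}{\partial p_1}\tilde H_\mu
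 =\sum_{r=1}^m c_{\mu,\mu/s_r}\,\tilde H_{\mu/s_r},
\end{equation}
where
\begin{equation}
c_{\mu,\nu}=\prod_{s\in \mathcal R}
 \frac{t^{\ell_\mu(s)}-q^{a_\mu(s)+1}}{t^{\ell_\nu(s)}-q^{a_\nu(s)+1}}
 \prod_{s\in \mathcal C}
 \frac{q^{a_\mu(s)}-t^{\ell_\mu(s)+1}}{q^{a_\nu(s)}-t^{\ell_\nu(s)+1}} .
\end{equation}
Here $\mathcal R$ (resp.\ $\mathcal C$) is the set of squares of $\nu$ in
the row (resp.\ column) of the removed corner.

\section{The extended Pieri formula}

\begin{theorem}\label{main}
Let $\mu$ be a partition of $n\ge2$, let $s$ be any square of $\mu$ and
let $\tau$ be its shadow. Then $M_{\mu/s}$ is the direct sum of $|\tau|$
copies of the regular representation of $\fS_{n-1}$, and
\begin{equation}\label{ext}
\ch M_{\mu/s}=\sum_{s_r\in\tau}c_{\tau,\tau/s_r}\,\tilde H_{\mu/s_r}.
\end{equation}
In particular, $\dim M_{\mu/s}=|\tau|\,(n-1)!$.
\end{theorem}

\noindent{\it Proof.} We first express $M_{\mu/s}$ in terms of $R_\mu$.

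\begin{lemma}\label{hole}
For $s=(i,j)\in\mu$, the bigraded $\fS_{n-1}$-modules $M_{\mu/s}$ and
$R_\mu/\Ann(x_n^iy_n^j)$ are isomorphic.
\end{lemma}

The operators $\sum_k\partial_{x_k}$ and $\sum_k\partial_{y_k}$ kill
$\Delta_\mu$, since they send each column of the determinant to a multiple
of another column. The elements of $M_\mu$ are therefore invariant under
translations. Hence setting $x_n=y_n=0$ is injective on $M_\mu$, and on
this space $\partial_{x_n},\partial_{y_n}$ are combinations of the other
derivatives. Put $h=\partial_{x_n}^i\partial_{y_n}^j\Delta_\mu$. Expanding
along the last row shows that $h|_{x_n=y_n=0}$ is a nonzero multiple of
$\Delta_{\mu/s}$. So the span of the derivatives of $h$ is mapped
isomorphically onto $M_{\mu/s}$. This span is dual, in each bidegree, to
$R_\mu/\Ann(x_n^iy_n^j)$, and the lemma follows.

We thus have to understand $R_\mu$ as a module over $S=\C[x,y]$, where
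$x=x_n$ and $y=y_n$. Let $I_\mu\subset S$ be the ideal spanned by the
$x^iy^j$ with $(i,j)\notin\mu$, and let $\omega_\mu$ be the $S$-module
dual to $S/I_\mu$. It has a basis indexed by the squares of $\mu$, on
which $x$ lowers the row index and $y$ lowers the column index. It is
generated by the corners. Let $E$ be a vector space with basis
$e_1,\dots,e_m$, where $e_r$ has weight
\begin{equation}
\xi_r=t^{-i_r}q^{-j_r}.
\end{equation}
The kernel of the surjection $E\otimes S\to\omega_\mu$ is generated by the
$m+1$ elements
\begin{equation}\label{rel}
\begin{gathered}
f_0=y^{j_1+1}e_1,\qquad f_m=x^{i_m+1}e_m,\\
f_r=x^{i_r-i_{r+1}}e_r-y^{j_{r+1}-j_r}e_{r+1}\qquad(0<r<m).
\end{gathered}
\end{equation}
Indeed, modulo these elements $x^py^ke_r$ depends only on $(i_r-p,j_r-k)$,
and it vanishes when one of these two numbers is negative.

For $s=(i,j)\in\mathbb N^2$, let $Q_s$ be the kernel of the map
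$E\otimes S\to\omega_\mu$ followed by multiplication by $x^iy^j$. The
image of this composite is isomorphic to $\omega_{\tau(s)}$. Hence $Q_s$
is generated by the $e_r$ with $s_r\notin\tau(s)$ together with the
elements \eqref{rel} written for the partition $\tau(s)$. For
$1\le d\le m$ we define
\begin{equation}
N_d(s)=\bigl(\Lambda^dE\otimes S\bigr)\big/
 \bigl\langle h_1\wedge\dots\wedge h_d:\ h_1,\dots,h_d\in Q_s\bigr\rangle,
\qquad N_d=N_d(0,0).
\end{equation}
Thus $N_d$ is the cokernel of the $d$-th exterior power of the matrix
\eqref{rel}, each $N_d(s)$ is a quotient of $N_d$, and $N_d(s)=0$ for
$s\notin\mu$. For $K\subset\{1,\dots,m\}$ we denote by $e_K$ the wedge
product of the $e_r$, $r\in K$, and by $\xi_K$ its weight. Finally, let
$b_r(s)$ be the number of columns of $\tau(s)$ whose last square lies in
the row of $s_r$. This number is $0$ when $s_r\notin\tau(s)$.

\begin{lemma}\label{step}
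Let $s=(i,j)\in\mu$ and $s'=(i+1,j)$. Multiplication by $x$ induces a map
$N_d(s')\to N_d(s)$, whose cokernel is
\begin{equation}\label{coker}
N_d(s)/xN_d(s)=\bigoplus_{|K|=d}\C[y]/\bigl(y^{\sum_{r\in K}b_r(s)}\bigr)\,e_K .
\end{equation}
This cokernel has dimension $\binom{m-1}{d-1}\bigl(|\tau(s)|-|\tau(s')|\bigr)$.
For $s'=(i,j+1)$, multiplication by $y$ likewise induces a map
$N_d(s')\to N_d(s)$, and the dimension of its cokernel is given by the
same expression.
\end{lemma}

Let $s_l$ be the last corner in $\tau(s)$. One of the generators of $Q_s$
is $x^{i_l-i+1}e_l$. Replacing it by $x^{i_l-i}e_l$ gives generators of
$Q_{s'}$. This is clear if $i_l>i$. If $i_l=i$, the new generator is
$e_l$; modulo $e_l$, the preceding relation becomes the last relation of
$\tau(s')$, or zero if $\tau(s')$ is empty. A nonzero wedge product of
generators contains the new generator at most once, so multiplication by
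$x$ is well defined. Modulo $x$, the nonzero generators of $Q_s$ are the
$\pm y^{b_r(s)}e_r$, which gives \eqref{coker}. The dimension follows
because $\sum_rb_r(s)$ is the number of columns of $\tau(s)$. The last
assertion is obtained by transposition.

Now take any path that starts at $(0,0)$, proceeds by steps $(1,0)$ and
$(0,1)$, and stops on leaving $\mu$. Summing Lemma~\ref{step} along it, we
find that
\begin{equation}\label{bound}
\dim N_d\le n\binom{m-1}{d-1},
\end{equation}
with equality only if all the maps met on the path are injective. The
following theorem will be proved in Section~5.

\begin{theorem}\label{dec}
Equality holds in \eqref{bound}. There are bigraded $\fS_{n-1}$-modules
$W_1,\dots,W_m$ and an isomorphism
\begin{equation}\label{decomp}
R_\mu\cong\bigoplus_{d=1}^mW_d\otimes N_d
\end{equation}
compatible with the bigrading and with the actions of $\fS_{n-1}$ and $S$.
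For each $r$, setting $x_n=y_n=0$ induces a surjection
$R_\mu\to R_{\mu/s_r}$. Its kernel is the sum of $(x_n,y_n)R_\mu$ and of
the spaces $W_{|K|}\otimes e_K$ with $r\notin K$.
\end{theorem}

Granting this, all the maps of Lemma~\ref{step} are injective, and
$\dim N_d(s)=|\tau|\binom{m-1}{d-1}$. Multiplication by $x^iy^j$ on $N_d$
is then the projection onto $N_d(s)$ followed by an injection. From
Lemma~\ref{hole} we get
\begin{equation}\label{Mdec}
M_{\mu/s}\cong R_\mu/\Ann(x_n^iy_n^j)\cong\bigoplus_dW_d\otimes N_d(s).
\end{equation}
By the last part of Theorem~\ref{dec}, the regular representation
$R_{\mu/s_r}$ is the sum of $\binom{m-1}{d-1}$ copies of each $W_d$. This
proves the first assertion of Theorem~\ref{main}.

For the character, the same part of Theorem~\ref{dec} gives
\begin{equation}\label{eps}
\tilde H_{\mu/s_r}=\sum_{d=1}^m\epsilon_d(r)\ch W_d,\qquad
\epsilon_d(r)=\sum_{K\ni r,\ |K|=d}\xi_K .
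\end{equation}
The $m$ polynomials on the left are linearly independent, hence so are the
$\ch W_d$. Comparing \eqref{decomp} with \eqref{pieri} therefore yields
\begin{equation}\label{chN}
\ch N_d=\sum_rc_{\mu,\mu/s_r}\,\epsilon_d(r).
\end{equation}
This holds for every partition, the case $n=1$ being trivial, and in
particular for $\tau$. Let $E''$ be the span of the $e_r$ with
$s_r\notin\tau$. The generators of $Q_s$ show that
\begin{equation}
N_d(s)=\bigoplus_{k\ge1}N_k^\tau\otimes\Lambda^{d-k}E'',
\end{equation}
where $N_k^\tau$ is the module $N_k$ of the partition $\tau$, with each
$e_r$ still given the weight $\xi_r$. Multiplying all the weights by one
monomial does not affect the validity of \eqref{chN}. It follows that
\begin{equation}
\ch N_d(s)=\sum_{s_r\in\tau}c_{\tau,\tau/s_r}\,\epsilon_d(r).
\end{equation}
Inserting this in \eqref{Mdec} and using \eqref{eps} gives \eqref{ext},
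which proves Theorem~\ref{main}.

\section{Properties of the nested Hilbert scheme}

Let $H_n$ be the Hilbert scheme of ideals $I\subset\C[x,y]$ of colength
$n$. It is smooth and irreducible of dimension $2n$, and it carries the
vector bundle $B_n$ with fibre $\C[x,y]/I$. The isospectral Hilbert scheme
$X_n\subset H_n\times\C^{2n}$ is the reduced fibre product of $H_n$ and
$\C^{2n}$ over $\C^{2n}/\fS_n$. The nested Hilbert scheme $Z$ consists of
the pairs $(I',I)\in H_{n-1}\times H_n$ with $I\subset I'$. We use the
following known results.

\begin{enumerate}
\item[(i)] \cite[Section~3]{H} The variety $X_n$ is normal. It is the
blowup of $\C^{2n}$ along the ideal $\mathcal J$ generated by the
alternating polynomials. The direct image of $\cO_{X_n}$ on $H_n$ is a
vector bundle $P_n$ of rank $n!$, and
$P_n^\vee\cong P_n\otimes(\det B_n)^{-1}$. The fibre of $P_n$ at $I_\mu$
is the quotient $R_\mu$ of $A_n$.

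\item[(ii)] (\cite{C,ES}; see also \cite[Section~3]{H}.) The scheme $Z$ is
smooth and irreducible of dimension $2n$. The locus in $Z$ where all the
points lie on a given line has dimension $n$.

\item[(iii)] \cite[Section~4]{H} Take further coordinates
$u_1,v_1,\dots,u_l,v_l$. For a map $f:\{1,\dots,l\}\to\{1,\dots,n\}$, let
$L_f\subset\C^{2n}\times\C^{2l}$ be the subspace $u_i=x_{f(i)}$,
$v_i=y_{f(i)}$. For $0\le k\le l$, let $R(k,l)$ be the coordinate ring of
the reduced union of the $L_f$ such that $n\notin\{f(1),\dots,f(k)\}$.
Then $R(k,l)$ is a free $\C[y_1,\dots,y_n]$-module.
\end{enumerate}

Statement (iii) is read off from \cite{H} as follows. Haiman proves that
the coordinate ring of the union of all the $L_f$ has a basis over
$\C[y_1,\dots,y_n]$, subsets of which span the ideals of certain
subarrangements $Y(m,r,k)$. The coordinate rings of these are therefore
free as well. Now $Y(1,1,k)$ is the union of the $L_f\cap\{x_1=0\}$ with
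$1\notin\{f(1),\dots,f(k)\}$. After the indices $1$ and $n$ are exchanged,
simultaneous translation of all the $x_i$ and $u_i$ identifies our union
with $Y(1,1,k)\times\C$.

Let $\tilde X_n=Z\times_{H_{n-1}}X_{n-1}$. It is finite and flat over $Z$,
hence Cohen--Macaulay. Over the locus of distinct points it is the space
of ordered $n$-tuples, so it is reduced and irreducible. With $(x_n,y_n)$
the support of $I'/I$, we have a projective birational map
\begin{equation}
g:\tilde X_n\to X_n ,
\end{equation}
and $g_*\cO=\cO$ by normality. We write $B$ and $B'$ for the pullbacks of
$B_n$ and $B_{n-1}$ to any of these spaces, and define the line bundle
$\cL$ on $Z$ and $\tilde X_n$ by
\begin{equation}\label{L}
0\to\cL\to B\to B'\to0 .
\end{equation}

The dual $B^\vee$ is a module over $\C[x,y]$, that is, a coherent sheaf
$\omega$ on $H_n\times\C^2$. To give $I'$ is to give a line subbundle of
$B$ stable under $x$ and $y$, or equivalently an invertible quotient of
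$\omega$. Thus
\begin{equation}\label{proj}
Z=\Proj\Sym\omega,\qquad\cL=\cO(-1),
\end{equation}
and $\tilde X_n$ is a closed subscheme of the pullback of this
$\Proj$ to $X_n$. The fibre of $\omega$ at a point is dual to the socle of
$\C[x,y]/I$ at that point. A local quotient of $\C[x,y]$ whose maximal
ideal has square zero has length at most $3$. So this socle has dimension
at most $2$ if $n\le3$, and at most $n-2$ if $n\ge4$.

We shall repeatedly use two elementary rules. They hold for higher direct
images as well as for cohomology. If $\dots\to G_1\to G_0\to G\to0$ is an
exact sequence of coherent sheaves on a variety, then
\begin{align}
H^{i+p}(G_p)=0\ \text{ for all }p\ge0\quad&\Longrightarrow\quad H^i(G)=0,\label{r1}\\
H^{p}(G_p)=0\ \text{ for all }p\ge1\quad&\Longrightarrow\quad
 H^0(G_0)\to H^0(G)\text{ is onto}.\label{r2}
\end{align}

\begin{theorem}\label{van}
For all $j\ge0$ and $i\ge\max(j,1)$,
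\begin{equation}\label{reg}
R^ig_*\cL^{j}=0 .
\end{equation}
\end{theorem}

\noindent{\it Proof.} The case $j=0$ is in \cite{H}, and we follow the
local cohomology method used there. Let $\cU_k$ be the image of
$B^{\otimes k}\to g_*(B'^{\otimes k})$.

\begin{lemma}\label{equiv}
On any open subset of $X_n$, the vanishing \eqref{reg} holds if and only
if the natural maps
\begin{equation}\label{u}
\cU_k\to Rg_*(B'^{\otimes k}),\qquad k\ge0,
\end{equation}
are isomorphisms in the derived category.
\end{lemma}

The $k$-th tensor power of the complex $\cL\to B$ is a left resolution of
$B'^{\otimes k}$, whose $p$-th term is a sum of copies of
$\cL^p\otimes B^{\otimes(k-p)}$. Since $B$ comes from $X_n$, the vanishing
\eqref{reg} and the rules \eqref{r1}, \eqref{r2} show that \eqref{u} is an
isomorphism. Conversely, the $j$-th tensor power of $B\to B'$ is a right
resolution of $\cL^j$ in degrees $0,\dots,j$. If the maps \eqref{u} are
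isomorphisms, its terms have no higher direct images. For $j\ge1$ its last
differential also remains onto after applying $g_*$, because the
surjection $B^{\otimes j}\to g_*(B'^{\otimes j})$ factors through
$B\otimes g_*(B'^{\otimes(j-1)})$. This gives \eqref{reg}.

\begin{lemma}\label{flat}
The sheaf $\cU_k$ is flat over $\C[y_1,\dots,y_n]$.
\end{lemma}

Each map $f:\{1,\dots,k\}\to\{1,\dots,n-1\}$ defines an evaluation
$B'^{\otimes k}\to\cO_{\tilde X_n}$. Together these give a map to
$\bigoplus_f\cO_{\tilde X_n}$ that is generically an isomorphism, hence
injective. It follows that $\cU_k$ is the subsheaf of
$\bigoplus_f\cO_{X_n}$ generated by $R(k,k)\subset\bigoplus_fA_n$. By (i),
it is the sheaf associated with the graded module
$\bigoplus_e\mathcal J^eR(k,k)$. It is therefore enough to show that each
$\mathcal J^eR(k,k)$ is flat.

Let $l=k+en$. Divide the last $en$ pairs $(u_i,v_i)$ into $e$ blocks of
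size $n$, and let $(\fS_n)^e$ act on $R(k,l)$ by permuting each block. The
sign-isotypic part is a direct summand, so it is flat by (iii). It is
spanned by the products of a polynomial in
$x_1,\dots,y_n,u_1,\dots,v_k$ with one alternating polynomial in each
block. An element of it vanishes on $L_f$ unless $f$ is bijective on each
block. It is consequently determined by its restriction to those $L_f$ for
which $f$ is increasing on each block. This restriction identifies the
sign-isotypic part with $\mathcal J^eR(k,k)$, as required.

We now argue by induction on $n$. If $n\le3$, then locally over $X_n$ the
scheme $\tilde X_n$ is closed in $\PP^1\times X_n$. So $R^ig_*=0$ for
$i\ge2$, while for $j=0,1$ the sheaf $R^1g_*\cL^j$ is a quotient of
$H^1(\PP^1,\cO(-j))\otimes\cO_{X_n}=0$.

Let $n\ge4$, and let $V\subset X_n$ be the locus $y_1=\dots=y_n$. Near a
point outside $V$, the $n$ points fall into two disjoint clusters. If the
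cluster containing the last point has size $r<n$, then $g$ is locally the
product of $\tilde X_r\to X_r$ with $X_{n-r}$, and $\cL$ comes from
$\tilde X_r$. By induction and Lemma~\ref{equiv}, the cone $\mathcal K$ of
\eqref{u} has its cohomology supported on $V$, so that
$\mathcal K=R\Gamma_V\mathcal K$.

The $n-1$ functions $y_i-y_n$ define $V$. They form a regular sequence on
$\cU_k$ by Lemma~\ref{flat}. They also form one on $\tilde X_n$, which is
Cohen--Macaulay, since by (ii) they cut out a locus of dimension $n+1$.
Hence both $R\Gamma_V\,\cU_k$ and
\begin{equation}
R\Gamma_VRg_*(B'^{\otimes k})=Rg_*R\Gamma_{g^{-1}(V)}(B'^{\otimes k})
\end{equation}
have no cohomology in degrees below $n-1$, and $\mathcal K$ has none in
degrees below $n-2$. On the other hand the fibres of $g$ have dimension at
most $n-3$, so $\mathcal K$ has no cohomology in degrees above $n-3$. Thus
$\mathcal K=0$, and Lemma~\ref{equiv} completes the proof of
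Theorem~\ref{van}.

\section{The decomposition of $R_\mu$}

We now prove Theorem~\ref{dec}. Let $\pi:Z\to H_n\times\C^2$ be the
projection, and let $P'$ be the pullback of $P_{n-1}$ to $Z$. The maps
$\tilde X_n\to Z$ and $X_n\to H_n\times\C^2$ are finite, the second being
defined by the last point. Since $g_*\cO=\cO$, the sheaf $\pi_*P'$ is the
direct image of $\cO_{X_n}$. Its restriction to $\{I_\mu\}\times\C^2$ is
therefore the $S$-module $R_\mu$, which is supported at the origin.

The torus $T=(\C^*)^2$, whose weights are the bidegrees, fixes the point
$o=(I_\mu,0)$. We replace $H_n\times\C^2$ by a $T$-stable affine
neighbourhood $U$ of $o$, shrunk whenever necessary, and we replace $Z$ by
$\pi^{-1}(U)$. Theorem~\ref{van} then reads
\begin{equation}\label{regP}
H^i(Z,P'(-j))=0\qquad\text{for }j\ge0,\ i\ge\max(j,1).
\end{equation}

The sheaf $\omega$ is flat over $H_n$ and restricts to $\omega_\mu$. So the
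presentation \eqref{rel} lifts to an equivariant presentation
\begin{equation}
F\otimes\cO_U\xrightarrow{\ \Phi\ }E\otimes\cO_U\to\omega\to0,
\qquad\dim F=m+1,
\end{equation}
and the entries of $\Phi$ vanish at $o$. Put $\PP=\Proj\Sym E$. By
\eqref{proj}, $Z$ is the zero scheme in $\PP\times U$ of the composite
$F\otimes\cO\to E\otimes\cO\to\cO(1)$, and $\pi^{-1}(o)=\PP$. The
codimension of $Z$ is $(m-1)+(2n+2)-2n=m+1$, so its equations form a
regular sequence.

Let $\mathcal S$ be the kernel of $E\otimes\cO\to\cO(1)$ on $\PP$. We
introduce the bundles
\begin{equation}
\cN_d=(\Lambda^dE\otimes\cO)/\Lambda^d\mathcal S\cong\Omega^{d-1}_\PP(d),
\qquad1\le d\le m,
\end{equation}
and use the same notation for their pullbacks. On resolutions of generic
determinantal varieties, these bundles and their direct images were
studied by Buchweitz, Leuschke and Van den Bergh \cite{BLV}. We only need
the isomorphism $\cN_d^\vee\cong\cN_{m+1-d}(-1)$ and the Koszul resolution
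\begin{equation}\label{kos}
\dots\to\Lambda^{d+2}E\otimes\cO(-2)\to\Lambda^{d+1}E\otimes\cO(-1)
\to\Lambda^dE\otimes\cO\to\cN_d\to0 .
\end{equation}

Both $Z$ and its subvariety $\PP$ are cut out of $\PP\times U$ by regular
sequences. Tate's resolution \cite[Theorem~4]{T} then provides an exact
sequence $\dots\to G_1\to G_0=\cO_Z\to\cO_\PP\to0$ on $Z$, with
\begin{equation}\label{tate}
G_p=\bigoplus_{k+2j=p}\Lambda^k\C^{2n+2}\otimes\Sym^jF\otimes\cO_Z(-j).
\end{equation}

\begin{lemma}\label{split}
There are $T\times\fS_{n-1}$-modules $W_d$ and an equivariant isomorphism
\begin{equation}\label{onP}
P'|_\PP\cong\bigoplus_{d=1}^mW_d\otimes\cN_d .
\end{equation}
\end{lemma}

Write $\cE=P'|_\PP$. Tensor \eqref{tate} with a twist of $P'$. From
\eqref{regP} and \eqref{r1} we obtain
\begin{equation}\label{regE}
H^i(\PP,\cE(-j))=0\qquad\text{for }i\ge j\ge1.
\end{equation}
The bundle $B$ is trivial on $\PP$, so $\det B'\cong\cO(1)$ there by
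\eqref{L}. Hence $\cE^\vee\cong\cE(-1)$ by (i). By Serre duality,
$H^i(\cE(-d))$ is dual to $H^{m-1-i}(\cE(d-m-1))$. For $1\le d\le m$ and
$i\le d-2$, the latter group vanishes by \eqref{regE}. So for these $d$ the
cohomology of $\cE(-d)$ is concentrated in degree $d-1$, and we put
$W_d=H^{d-1}(\cE(-d))$.

Beilinson's spectral sequence \cite{B},
\begin{equation}
E_1^{-p,i}=H^i\bigl(\cE(-1-p)\bigr)\otimes\Omega_\PP^p(p)
\ \Longrightarrow\ \cE(-1),\qquad0\le p\le m-1,
\end{equation}
is then concentrated on the diagonal $i=p$. It gives $\cE$ an equivariant
filtration with quotients $W_d\otimes\cN_d$. There are no higher $\Ext$
groups between the $\Omega^p_\PP(p)$ \cite{B}, so the filtration splits.
It splits equivariantly because $T\times\fS_{n-1}$ is reductive. This
proves the lemma.

The ring $R_\mu$ depends on more than the restriction of $P'$ to $\PP$,
since $x_n$ and $y_n$ vanish there. We therefore extend the splitting.

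\begin{lemma}\label{lift}
The isomorphism \eqref{onP} extends equivariantly to $Z$.
\end{lemma}

We claim that the restriction $\Hom_Z(\cN_d,P')\to\Hom_\PP(\cN_d,\cE)$ is
onto. By \eqref{tate} and \eqref{r2}, it suffices to check that
\begin{equation}
H^p\bigl(Z,\cN_{m+1-d}\otimes P'(-1-j)\bigr)=0
\qquad\text{for }p\ge1,\ 0\le2j\le p .
\end{equation}
By \eqref{kos} and \eqref{r1}, this follows from the vanishing of
$H^{p+k}(Z,P'(-1-j-k))$ for all $k\ge0$. That vanishing is a case of
\eqref{regP}, because $p\ge j+1$. So \eqref{onP} lifts to a map
$\bigoplus_dW_d\otimes\cN_d\to P'$, which can be chosen equivariant by
reductivity. It is an isomorphism near $\PP$. As $\pi$ is proper, it is an
isomorphism on $Z$ once $U$ has been shrunk.

Let $\bar N_d$ be the restriction of $\pi_*\cN_d$ to
$\{I_\mu\}\times\C^2$. Lemma~\ref{lift} gives
\begin{equation}\label{bar}
R_\mu\cong\bigoplus_dW_d\otimes\bar N_d ,
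\end{equation}
and it remains to identify $\bar N_d$. Tensor \eqref{kos} with the Koszul
complex of the equations of $Z$. This gives a resolution of $\cN_d|_Z$ on
$\PP\times U$ whose $p$-th term is a sum of copies of $\cO(-p)$. By
\eqref{r2}, the map $\Lambda^dE\otimes\cO_U\to\pi_*\cN_d$ is onto. It kills
the image of $\Lambda^d\Phi$, because on $Z$ the image of $\Phi$ lies in
$\mathcal S$. Hence $\bar N_d$ is a quotient of $N_d$.

The point $(I_{\mu/s_r},I_\mu)$ of $\PP$ is the quotient of $E$ by the span
of the $e_k$ with $k\ne r$. At this point, the fibre of $\cN_d$ is the
quotient of $\Lambda^dE$ by the $e_K$ with $r\notin K$, and the fibre of
$P'$ is $R_{\mu/s_r}$. Evaluating sections of $P'$ at it is the map
$R_\mu\to R_{\mu/s_r}$ that sets $x_n=y_n=0$. This gives the kernel stated
in Theorem~\ref{dec}. It also gives \eqref{eps}, so that no $W_d$ is zero.
Finally, \eqref{bar} and \eqref{bound} imply that
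\begin{equation}
n!=\sum_d\dim W_d\,\dim\bar N_d\le\sum_d\dim W_d\,\dim N_d
\le n\sum_d\binom{m-1}{d-1}\dim W_d=n!\,.
\end{equation}
Thus $\bar N_d=N_d$ and equality holds in \eqref{bound}. This proves
Theorem~\ref{dec}.

\section{Intersections and bases}

The relations defining $N_d$ vanish at $x=y=0$. Theorem~\ref{dec} thus
gives
\begin{equation}
R_\mu/(x_n,y_n)R_\mu=\bigoplus_{K\neq\emptyset}R^K,
\qquad R^K=W_{|K|}\otimes e_K ,
\end{equation}
where the left side is a quotient of $A_{n-1}$. Let $M^K\subset A_{n-1}$ be
the orthogonal complement of the preimage of
$\bigoplus_{K'\ne K}R^{K'}$. It is dual to $R^K$. Choose a set
$\mathcal B_K\subset A_{n-1}$ of bihomogeneous polynomials that maps to a
basis of $R^K$. For a shadow $\tau$, let $\tau_K$ be the partition formed
by those columns of $\tau$ whose last square lies in the row of some $s_r$
with $r\in K$.

\begin{theorem}\label{pieces}
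Let $s\in\mu$ have shadow $\tau$, and put $D_x=\sum_{k<n}\partial_{x_k}$
and $D_y=\sum_{k<n}\partial_{y_k}$.
\begin{enumerate}
\item[(i)] The sum of the $M^K$ is direct, and
\begin{equation}
M_{\mu/s_r}=\bigoplus_{K\ni r}M^K,\qquad\ch M^K=\xi_K\ch W_{|K|}.
\end{equation}
\item[(ii)] A basis of $M_{\mu/s}$ is given by the polynomials
\begin{equation}\label{basis}
D_x^pD_y^k\,h(\partial)\,\Delta_{\mu/s},\qquad
K\neq\emptyset,\quad(p,k)\in\tau_K,\quad h\in\mathcal B_K .
\end{equation}
\item[(iii)] The extended Pieri formula can be written as
\begin{equation}\label{pos}
\sum_{s_r\in\tau}c_{\tau,\tau/s_r}\,\tilde H_{\mu/s_r}
=\sum_{K\neq\emptyset}\Bigl(\sum_{(p,k)\in\tau_K}t^pq^k\Bigr)\ch M^K .
\end{equation}
\end{enumerate}
\end{theorem}

\noindent{\it Proof.} Part (i) is dual to the last assertion of
Theorem~\ref{dec}. For (ii), let $s=(i,j)$ and
$R'=R_\mu/\Ann(x_n^iy_n^j)$. By \eqref{Mdec} and the injectivity of the
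maps of Lemma~\ref{step},
\begin{equation}
x^pR'/x^{p+1}R'\cong\bigoplus_dW_d\otimes N_d(i+p,j)/xN_d(i+p,j).
\end{equation}
The number $\sum_{r\in K}b_r(i+p,j)$ is the length of row $p$ of $\tau_K$.
So, by \eqref{coker}, the $k$-th quotient of the $y$-adic filtration of
this module has as a basis the classes of the $x^py^kh$ with
$(p,k)\in\tau_K$ and $h\in\mathcal B_K$. Note that these classes depend
only on $h$ modulo $(x,y)R_\mu$. The $x^py^kh$ therefore form a basis of
$R'$. Applying them as differential operators to
$\partial_{x_n}^i\partial_{y_n}^j\Delta_\mu$ and setting $x_n=y_n=0$, as in
Lemma~\ref{hole}, gives \eqref{basis} up to nonzero constants. Part (iii)
is the character of the same filtration, combined with \eqref{ext}.

Part (i) is the decomposition predicted in \cite{BG}, and bases of the form
\eqref{basis} were predicted by F.~Bergeron and Haiman; see
\cite{BG,BBGHT}. As an example, take $\mu=(3,2)$ and $s=(0,1)$, so that
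$\tau=(2,1)$. Then $M_{\mu/s}$ has dimension $72$, and its character is
\begin{equation}
\begin{split}
\frac{q-t^2}{q-t}\,\tilde H_{(3,1)}&+\frac{t-q^2}{t-q}\,\tilde H_{(2,2)}\\
&=(1+q+t)\ch M^{\{1,2\}}+(1+t)\ch M^{\{1\}}+\ch M^{\{2\}} .
\end{split}
\end{equation}

Two questions are left open. We do not have explicit polynomials for the
sets $\mathcal B_K$, so \eqref{pos} is not a tableau rule for the
$q,t$-Kostka polynomials. Nor do we prove Aval's conjecture \cite{A}, which
extends the dimension formula of Theorem~\ref{main} to sums of modules with
several squares removed. The present method would require a version of
statement (iii) of Section~4 in which the maps $f$ avoid several indices
instead of one.

\end{document}
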